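\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amscd}
\newtheorem{lem}{Lemma}[section]
\newtheorem{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sg}{sg}

\begin{document}
\title{Positivity of Li's Form and Unitarity of Theta Lifts\\ for Type I Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(G_1,G_2)$ be a real dual pair of type I and let $\pi$ be an irreducible unitary representation of $MG_1$. We prove Jian-Shu Li's conjecture that the Hermitian form $(,)_\pi$ is positive semidefinite whenever its defining integral converges absolutely. There is no restriction on the sizes of the groups. We also prove that $(,)_\pi$ is nonzero exactly when $\pi$ occurs in the theta correspondence, and that the full theta lift is then irreducible and unitary.

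The same conclusions hold outside the range of convergence, provided the zeta integrals of $\pi$ have no pole on $[0,\infty)$. An example shows that a pole arbitrarily close to the origin can destroy unitarity.
\end{abstract}

\section{Introduction}
Let $(G_1,G_2)$ be an irreducible type I dual pair in a real symplectic group $Sp$. Either group may be the larger one. As in \cite{He}, $MS$ denotes the preimage of a subgroup $S$ in the metaplectic double cover, and $\epsilon$ is the nontrivial element over the identity. Fix maximal compact subgroups $K_i\subseteq G_i$, and let $\f g_i$ be the Lie algebra of $G_i$. Let $\mc P$ be the space of polynomials in a compatible Fock model of the oscillator representation $\omega$, and let $\phi_0=1\in\mc P$ be the Gaussian. Unless we say otherwise, representations are Harish-Chandra modules. We write $\pi^c$ for the contragredient of $\pi$ and $\pi^h$ for its Hermitian dual.

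Throughout, $\pi$ is an irreducible admissible representation of $MG_1$ with $\pi(\epsilon)=-1$. Its full theta lift is the space of coinvariants
$$\Theta(\pi)=(\mc P\otimes\pi^c)_{\f g_1,MK_1}.$$
Howe \cite{Howe} proved that $\Theta(\pi)$ is a $(\f g_2,MK_2)$-module of finite length which, if nonzero, has a unique maximal proper submodule. The quotient is the theta lift $\theta(\pi)$. We put $\theta(\pi)=0$ if $\Theta(\pi)=0$.

For unitary $\pi$, identify $\pi^c$ with the complex conjugate of $\pi$. Li's form on $\mc P\otimes\pi^c$ is
\begin{equation}\label{li}
(\phi\otimes v,\psi\otimes u)_\pi=\int_{G_1}(\omega(g)\phi,\psi)\,(u,\pi(g)v)\,dg .
\end{equation}
The integrand does not depend on the lift of $g$ to $MG_1$. We call $\pi$ {\it convergent} if these integrals converge absolutely. This includes the semistable range of \cite{He0}. Li conjectured that the form is positive semidefinite whenever it is defined and that, if nonzero, it yields an irreducible unitary representation realizing $\theta(\pi)$ (\cite{Li2}; the statement is recalled in \cite{Chai}).

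Li proved this in the stable range \cite{Li1}, where Loke and Ma later showed that $\Theta(\pi)$ is irreducible, with one exception \cite{LM}. In the semistable range, He proved that a nonzero $(,)_\pi$ realizes $\theta(\pi)$ \cite{He0}. The main theorem of \cite{He} gives positivity when $G_2$ has large enough Witt index and an auxiliary tensor product involving $\pi$ is weakly contained in $L^2(G_1)$. Harris, Li and Sun generalized the positivity argument \cite{HLS}. Barbasch, Ma, Sun and Zhu deduced positivity for their {\it overconvergent} representations (\cite[Theorem 6.15]{BMSZ}, \cite[Section 5.3]{Zhu}), which is the best earlier result known to us. These proofs rest on temperedness, and in general they require more than convergence. They give the unitarity of $\theta(\pi)$ only after $(,)_\pi$ has been shown not to vanish.

We remove all these hypotheses, and we weaken convergence as well. In Part II we define a function $0<\Psi\le 1$ on $G_1$, and a space $\mc F$ of functions on $MG_1$ containing the matrix coefficients of $\mc P$. For $F\in\mc F$ and a matrix coefficient $c$ of $\pi^c$, the zeta integral
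\begin{equation}\label{zeta}
Z(s;F,c)=\int_{G_1}F(g)\,c(g)\,\Psi(g)^s\,dg\qquad(\Re s\gg0)
\end{equation}
continues meromorphically to $\mb C$. We say that $\pi$ is {\it regular at} $s_0$ if none of these functions has a pole at $s_0$. If $\pi$ is regular at $0$, we define $(,)_\pi$ by inserting $\Psi^s$ in (\ref{li}) and evaluating at $s=0$. For nonunitary $\pi$, the same procedure pairs $\mc P\otimes\pi^c$ with $\mc P\otimes(\pi^h)^c$.

\begin{thm}[Main Theorem]\label{main}
Let $\pi$ be unitary. Suppose that $\pi$ is convergent or, more generally, that $\pi$ is regular at every real $s\ge0$. Then
\begin{enumerate}
\item $(,)_\pi$ is positive semidefinite;
\item its radical is the kernel of $\mc P\otimes\pi^c\to\Theta(\pi)$, so $(,)_\pi\ne0$ if and only if $\theta(\pi)\neq0$;
\item $\Theta(\pi)=\theta(\pi)$, and this module is zero or irreducible and unitary.
\end{enumerate}
\end{thm}

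Part of this needs neither unitarity nor the whole half-line.

\begin{thm}\label{second}
Suppose $\pi$ is regular at $0$. Then $(,)_\pi$ induces a nondegenerate pairing between $\Theta(\pi)$ and $\Theta(\pi^h)$. Moreover $\Theta(\pi)=\theta(\pi)$, and $H_i(\f g_1,MK_1;\mc P\otimes\pi^c)=0$ for $i>0$.
\end{thm}

\noindent{\it Remarks:}
\begin{enumerate}
\item Li stated his conjecture for smooth vectors. Corollary \ref{smooth} proves it in that form, for all real type I pairs.
\item The hypothesis of Theorem \ref{main} cannot be relaxed to regularity on $[\delta,\infty)$ for any $\delta>0$. For the spherical complementary series of $O(p,1)$, the lift is nonunitary as soon as the parameter passes the boundary of convergence. On the other hand, the theorem does apply to some representations that are not convergent. See Theorem \ref{example}.
\item The integrals (\ref{zeta}) are the archimedean integrals of the doubling method in polar coordinates, and their poles are governed by the standard $L$-factor \cite{LR}. We do not use this. An equivalence like (2) is predicted by \cite[Conjecture 11.5]{GQT} and is left open there at real places.
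\item Higher theta lifts were introduced in \cite{APS}. For $p$-adic results in the spirit of Theorem \ref{second}, see \cite{CZ}. Our method is archimedean.
\item We do not settle the limiting case in which $0$ is the largest real pole. See Conjecture \ref{endpoint}.
\end{enumerate}

The proof runs as follows. The $MK_2$-isotypic components of $\mc P$ give unitary lowest weight modules of a group $H\supseteq G_1$. In Part I we place these modules in a family of categories $\mc O_s$. In Part II we extend the integrand of (\ref{li}) to all objects of $\mc O_s$. In Part III we show that taking coinvariants with $\pi^c$ is an exact functor compatible with duality. The starting point there is a density argument of Loke and Ma \cite[Section 2]{LM}. In Part IV we compute signatures by letting $s$ tend to $+\infty$, where the integral concentrates on $K_1$. This use of the Jantzen filtration is modeled on the proofs by Vogan \cite{Vogan} and Wallach \cite{Wallach} that cohomological induction preserves unitarity. We end with the orthogonal and symplectic pairs.

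\section{Part I: Lowest Weight Modules}
\subsection{Setup}
Write $\f g_1=\f k\oplus\f p$ for the real Cartan decomposition. Define $H\supseteq G_1$ by the following table. In the last column $G_1$ is embedded diagonally.
$$\begin{array}{c|c|c|c|c|c}
G_1&O(p,q)&Sp(p,q)&O(n,\mb C)&Sp_{2n}(\mb C)&Sp_{2n}(\mb R),\ U(p,q),\ O^*(2n)\\ \hline
H&U(p,q)&U(2p,2q)&O^*(2n)&Sp_{4n}(\mb R)&G_1\times G_1
\end{array}$$
The inclusion of $G_1$ in $Sp$ extends to a homomorphism from $H$ onto the centralizer of $K_2$. (If $H=G_1\times G_1$ and $G_2$ is compact, one factor lies in the kernel.) Let $U\supseteq K_1$ be the maximal compact subgroup of $H$ adapted to the Fock model. It is connected. Let $MU$ be the pullback of the metaplectic cover to $U$.

Realize $H$ in $GL_d(\mb C)$ by its defining representation. Here $Sp_{2n}(\mb R)$ and $O^*(2n)$ are taken inside $U(n,n)$, and products are block diagonal. Then $U$ consists of unitary matrices. It is the centralizer in $H$ of a Hermitian matrix $J$ with $J^2=1$ and $iJ\in\mathrm{Lie}(U)$. For $G_1\times G_1$ we take $J$ of the form $(J_1,-J_1)$. The complexified Lie algebra of $H$ is the sum
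$$\f h=\f h^-\oplus\f u\oplus\f h^+$$
of the eigenspaces of $\ad J$ for $-2,0,2$. Let $\zeta(A)=\tr(JA)$. This is a character of $\f u$, and $\zeta(J)=d$. With the appropriate sign of $J$, the following facts hold.
\begin{itemize}
\item[(A)] The elements of $\f p$ are Hermitian matrices anticommuting with $J$, and $\f p$ is closed under odd powers. The projections $Y\mapsto Y^\pm$ identify $\f p$ with real forms of $\f h^\pm$. The character $\zeta$ vanishes on $\f k$.
\item[(B)] The space $\f h^+$ acts on $\mc P$ by multiplication by quadratic forms. There is an orthogonal decomposition $\mc P=\bigoplus_\tau L_\tau\otimes\tau$ over the $MK_2$-types $\tau$ of $\mc P$, and each $L_\tau$ is an irreducible unitary lowest weight $(\f h,MU)$-module.
\end{itemize}
Fact (A) is read off from the table. For (B), see \cite[Section 3]{Howe} and \cite{KV}.

\subsection{The Categories $\mc O_s$}
Let $\mc E$ be the set of irreducible representations of $MU$ occurring in $\mc P\otimes(\f h^+)^{\otimes k}$ for some $k\ge0$. Give each of them an invariant inner product.

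\begin{defn}
For $s\in\mb R$, an object of $\mc O_s$ is a finitely generated $\f h$-module $X$ with a compatible locally finite action of $MU$ such that
\begin{enumerate}
\item all $MU$-types of $X$ lie in $\mc E$;
\item $\f u$ acts by the differential of the $MU$-action plus $s\zeta$.
\end{enumerate}
\end{defn}

Each $L_\tau$ lies in $\mc O_0$. The eigenvalues of $J$ on $X\in\mc O_s$ are bounded below, so $\f h^-$ acts locally nilpotently. Since $\zeta|_{\f k}=0$, every $X$ is a $(\f g_1,MK_1)$-module on which $\epsilon$ acts by $-1$. Thus we can vary $s$ while keeping $\pi$ fixed.

For $E\in\mc E$, let $N(E,s)\in\mc O_s$ be the generalized Verma module with lowest $MU$-type $E$. Its underlying space $S(\f h^+)\otimes E$ does not depend on $s$. It has a unique invariant Hermitian form $\la,\ra_s$ extending the inner product of $E$, called the Shapovalov form. The action and the form are polynomial in $s$. The radical of the form is the maximal proper submodule, and we denote the quotient by $L(E,s)$. Write $E'\succ_sE$ if $L(E',s)$ is a composition factor of this radical.

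Choose positive roots of $\f h$ containing those of $\f h^+$, with half sum $\rho_{\f h}$. Let $\lambda_E$ be the lowest weight of $E$. We use the following standard facts (\cite[Chapter 9]{Hum}, \cite{EHW}).
\begin{itemize}
\item[(C)] Objects of $\mc O_s$ have finite length and finite $MU$-multiplicities. The simple objects are the $L(E,s)$. The $MU$-finite Hermitian dual $X\mapsto X^h$ is an exact duality of $\mc O_s$ that fixes each simple object.
\item[(D)] $N(E,s)$ is irreducible unless $\la\lambda_E+s\zeta-\rho_{\f h},\alpha^\vee\ra$ is a negative integer for some root $\alpha$ of $\f h^+$. So the points of reducibility form a discrete set. For $s\gg0$ the Shapovalov form is positive definite.
\end{itemize}

All our inductions rest on the next lemma.

\begin{lem}\label{stop}
There is no infinite sequence $E_0,E_1,\ldots$ in $\mc E$, together with real numbers $s_0\le s_1\le\cdots$, such that $E_{n+1}\succ_{s_n}E_n$ for all $n$.
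\end{lem}
Proof: Put $b(E)=(\lambda_E-\rho_{\f h})(J)$. With respect to the trace form,
$$\|\lambda_E+s\zeta-\rho_{\f h}\|^2=q(E)+\frac{(b(E)+sd)^2}{d},$$
where $q(E)\ge0$ does not depend on $s$. If $E'\succ_sE$, the Casimir operator shows that this quantity is the same for $E$ and $E'$. Also $b(E')\ge b(E)+2$. In an infinite sequence we would therefore have $b(E_n)+s_nd\ge0$ for all large $n$. For these $n$, $q(E_{n+1})\le q(E_n)-4/d$. This contradicts $q\ge 0$. Q.E.D.

\medskip
In particular, for fixed $s$ we may argue by induction along $\succ_s$. One consequence is that the classes of the $N(E,s)$ generate the Grothendieck group of $\mc O_s$.

\section{Part II: Zeta Integrals}
\subsection{Matrix Coefficients}
For $g=k\exp Y$ with $k\in MK_1$ and $Y\in\f p$, put
$$z=\tanh Y,\qquad z'=\Ad(k)z,\qquad l(Y)=-J\log\cosh Y,\qquad m(g)=k\exp l(Y).$$
By (A), every odd real function of $Y$ lies in $\f p$. So $Y\mapsto z$ is a diffeomorphism from $\f p$ onto its open unit ball $\Omega$ for the operator norm. If $w\in\f p$ is an odd function of $Y$ with $w^2=\log\cosh Y$, then
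\begin{equation}\label{l}
l(Y)=-[w^+,w^-]\in\f u .
\end{equation}
We let $m(g)$ act on any locally finite representation of $MU$ by complexification. Multiplying block matrices gives Harish-Chandra's factorization in $GL_d(\mb C)$:
\begin{equation}\label{hc}
g=\exp(z'^+)\,m(g)\,\exp(z^-).
\end{equation}
The spectrum of $Y$ is symmetric about $0$, so we may define
\begin{equation}\label{psi}
\Psi(g)=e^{\zeta(l(Y))}=\det(\cosh Y)^{-1}=\det(1-z)=2^d\det(1+g^*g)^{-1}.
\end{equation}
Let $R$ denote right differentiation. The last expression in (\ref{psi}) gives
\begin{equation}\label{dpsi}
R(A)\Psi=-\tr(Az)\,\Psi\qquad(A\in\f p).
\end{equation}

\begin{defn}
$\mc F$ is the linear span of the functions $g\mapsto(m(g)f(z),f'(z'))$, where $E\in\mc E$ and $f,f'$ are $E$-valued polynomials on $\f p$.
\end{defn}

Replacing $g$ by $g^{-1}$ replaces $(z,z',m)$ by $(-z',-z,m^*)$ and fixes $\Psi$. Hence $\mc F$ is stable under $F\mapsto F^*$, where $F^*(g)=\overline{F(g^{-1})}$.

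For $X\in\mc O_s$, $x\in X$ and $y\in X^h$, define
$$F_{x,y}(g)=\Psi(g)^s\,\la\exp(z'^+)\,m(g)\,\exp(z^-)x,\ y\ra .$$
Only finitely many terms of the exponential series contribute.

\begin{lem}\label{coef}
\begin{enumerate}
\item $F_{x,y}\in\mc F\Psi^s$, and $F_{Tx,y}=F_{x,T^hy}$ for every morphism $T$ of $\mc O_s$.
\item $F_{x,y}^*=F_{y,x}$. For $k\in MK_1$ and $A\in\f g_1$, we have $F_{x,y}(gk)=F_{kx,y}(g)$ and $R(A)F_{x,y}=F_{Ax,y}$.
\item If $s=0$ and $X\subseteq\mc P$, then $F_{x,y}(g)=(\omega(g)x,y)$.
\end{enumerate}
\end{lem}
Proof: The adjoint of $\exp(z'^+)$ is $\exp(-z'^-)$, and both $\exp(z^-)x$ and $\exp(-z'^-)y$ are polynomials. This gives (1). The first two identities of (2) follow from the definition.

For the third, write $g\exp(tA)=e^{a(t)}m(t)e^{b(t)}$ as in (\ref{hc}), with $a(t)\in\f h^+$ and $b(t)\in\f h^-$. Differentiating at $t=0$ gives
$$A=\Ad(me^b)^{-1}\dot a+\Ad(e^{-b})(m^{-1}\dot m)+\dot b.$$
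By (\ref{psi}) and $\zeta|_{\f k}=0$, the logarithmic derivative of $\Psi$ along this curve is $\zeta(m^{-1}\dot m)$. So the logarithmic derivative of the operator $\Psi^sm$ on $X$ is the action of $m^{-1}\dot m\in\f u$. The product rule now shows that the derivative of $\Psi^se^ame^bx$ is $\Psi^se^ame^bAx$.

In (3), both sides are real analytic. By (2) they have the same derivatives at every point of $MK_1$, and $MK_1$ meets every component of $MG_1$. Q.E.D.

\begin{lem}\label{bound}
Every $F\in\mc F$ is bounded by a constant multiple of $|(\omega(g)\phi_0,\phi_0)|$.
\end{lem}
Proof: Take $w$ as in (\ref{l}). In suitable orthonormal coordinates, $\omega(w^+)$ is multiplication by $\frac12\sum a_jx_j^2$. Since $\omega(w^-)=-\omega(w^+)^*$,
$$\omega(l(Y))=-\sum_j|a_j|^2\Big(x_j\frac{\partial}{\partial x_j}+\frac12\Big).$$
The largest eigenvalue of this operator occurs on $\phi_0$. Next, if $B$ is the nonzero block of $w^+$, then $\ad l(Y)$ acts on $\f h^+$ by $C\mapsto-BB^*C-CB^*B$. Its eigenvalues are nonpositive. Hence, for $E\in\mc E$, the norm of $m(g)$ on $E$ is at most its norm on $\mb C\phi_0$. The latter is $|(\omega(g)\phi_0,\phi_0)|$ by Lemma \ref{coef}(3). Finally, $z$ and $z'$ stay in the bounded set $\Omega$. Q.E.D.

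\medskip
The matrix coefficients of $\pi^c$ have a common exponential bound in $\|Y\|$, and $\Psi\le1/\cosh\|Y\|$. So all the integrals (\ref{zeta}) converge absolutely on a common right half-plane.

\subsection{The Integral for a Verma Module}
Put $\sigma=\pi^c$, and put $c_{u,v}(g)=\la\sigma(g)u,v\ra$ for $u\in\sigma$, $v\in\sigma^h$. For $X\in\mc O_s$, let
$$\Phi_i(X)=H_i(\f g_1,MK_1;X\otimes\sigma),\qquad\Phi'_i(X)=H_i(\f g_1,MK_1;X\otimes\sigma^h).$$
Write $\Phi=\Phi_0$ and $\Phi'=\Phi'_0$ for the coinvariants. Fact (B) gives
\begin{equation}\label{sum}
\Theta(\pi)=\bigoplus_\tau\Phi(L_\tau)\otimes\tau,\qquad\Theta(\pi^h)=\bigoplus_\tau\Phi'(L_\tau)\otimes\tau .
\end{equation}
For large $s$, Lemma \ref{coef} shows that
\begin{equation}\label{pair}
[x\otimes u,\ y\otimes v]_s=\int_{G_1}F_{x,y}(g)\,c_{u,v}(g)\,dg
\end{equation}
is a sesquilinear pairing between $\Phi(X)$ and $\Phi'(X^h)$.

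Let $N=N(E,s)$. An element $Y\in\f p$ acts on $N$ as $Y^++Y^-$, where $Y^+$ raises the degree and $Y^-$ lowers it. By (A), the natural map
\begin{equation}\label{free}
\mc U(\f g_1)\otimes_{\mc U(\f k)}E\longrightarrow N
\end{equation}
induces an isomorphism of associated graded spaces, independent of $s$. So (\ref{free}) is an isomorphism, and its inverse is polynomial in $s$. Hence $N\otimes\sigma\cong\mc U(\f g_1)\otimes_{\mc U(\f k)}(E\otimes\sigma)$ is projective, and
\begin{equation}\label{verma}
\Phi(N)\cong(E\otimes\sigma)^{K_1},\qquad\Phi_i(N)=0\quad(i>0).
\end{equation}
The same holds for $\Phi'$. By right exactness, $\Phi(X)$ and $\Phi'(X)$ are finite dimensional for every $X\in\mc O_s$.

For $y\in N^h$, define an $E$-valued polynomial $f_y$ on $\f p$ by
$$\la\exp(z^+)e,y\ra=(e,f_y(z))\qquad(e\in E).$$
By (A), every $E$-valued polynomial arises from exactly one $y$. Let $\xi=\sum_ie_i\otimes u_i\in(E\otimes\sigma)^{K_1}$. The integrand of $[\xi,y\otimes v]_s$ is right $K_1$-invariant, so
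\begin{equation}\label{ball}
[\xi,\ y\otimes v]_s=\int_\Omega(\varphi_{\xi,v}(z),f_y(z))\,\det(1-z)^s\,d\mu(z).
\end{equation}
Here $\mu$ is the invariant measure of $G_1/K_1\cong\Omega$, and
$$\varphi_{\xi,v}(z)=\sum_ic_{u_i,v}(\exp Y)\,\exp(l(Y))e_i .$$
Identify $E$ with the space of $y\in N^h$ for which $f_y$ is constant. Let $B_E(s)$ be the restriction of $[,]_s$ to $(E\otimes\sigma)^{K_1}\times(E\otimes\sigma^h)^{K_1}$.

\begin{lem}\label{large}
For large real $s$, $B_E(s)$ is nondegenerate. If $\pi$ is unitary, it is positive definite.
\end{lem}
Proof: The function $\det(1-z)$ on $\Omega$ equals $1$ at $0$, and its supremum outside any neighborhood of $0$ is less than $1$. So as $s\to+\infty$, the integral (\ref{ball}) divided by $\int_\Omega\det(1-z)^sd\mu$ tends to $(\varphi_{\xi,v}(0),f_y(0))$. Thus a positive multiple of $B_E(s)$ tends to the tensor product of the given pairings on $E$ and $\sigma$. Q.E.D.

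\subsection{Meromorphic Continuation}
The continuation is familiar from the doubling method. We give a proof in our setting.

\begin{thm}\label{mero}
Every $Z(s;F,c)$ continues meromorphically to $\mb C$. If $\pi$ is convergent, then $\pi$ is regular at every $s\ge0$, and $Z(0;F,c)=\int Fc\,dg$.
\end{thm}
Proof: Fix $E$. For large real $s$, the Shapovalov form identifies $N$ with $N^h$. On each $MU$-isotypic component, the inverse of this identification is rational in $s$. By (\ref{free}), a fixed element of $N\otimes\sigma$ has the same image in $\Phi(N)$ as an element of $(E\otimes\sigma)^{K_1}$ depending polynomially on $s$. Likewise, a fixed element of $N^h\otimes\sigma^h$ has the same image in $\Phi'(N^h)$ as an element of $(E\otimes\sigma^h)^{K_1}$ depending rationally on $s$. So each integral (\ref{pair}) for $N$ is a $\mb C(s)$-linear combination of the matrix entries of $B_E(s)$.

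Apply this to (\ref{ball}) with $f_y(z)=\det(1-z)e$, $e\in E$. We get $B_E(s+1)=B_E(s)A(s)$ with a rational matrix $A(s)$. By Lemma \ref{large}, $\det A(s)$ is not identically zero. This relation continues $B_E(s)$ meromorphically to $\mb C$, and with it all the integrals (\ref{pair}) for $N$.

Now let $F=(m(g)f(z),f'(z'))$ with $f$ homogeneous of degree $k$. We use induction on $k$, for all $E$ at once. When $N$ is irreducible, $x\mapsto(z^-)^kx/k!$ is a bijection from $S^k(\f h^+)\otimes E$ onto the homogeneous $E$-valued polynomials of degree $k$. Indeed, the dimensions agree, and the kernel lies in the radical of the Shapovalov form. Choose $x(s)$, rational in $s$, mapping to $f$. Choose $y$ with $f_y=f'$. Then $\Psi^{-s}F_{x(s),y}-F$ is a $\mb C(s)$-linear combination of generators of $\mc F$ of degree less than $k$ in $z$. This completes the induction.

If $\pi$ is convergent, Lemma \ref{bound} shows that $Fc$ is integrable. The integral (\ref{zeta}) is then holomorphic for $\Re s>0$, and bounded and continuous for $\Re s\ge0$. Q.E.D.

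\section{Part III: Exactness and Nondegeneracy}
In this part $s$ is real and $\pi$ is regular at $s$. Then $\pi^h$ is regular at $s$ too, because $Z(t;F^*,c^*)=\overline{Z(\bar t;F,c)}$. For $X\in\mc O_s$, we define $[x\otimes u,y\otimes v]_s$ as the value at $t=0$ of the continuation of
$$\int_{G_1}F_{x,y}\,c_{u,v}\,\Psi^t\,dg .$$
For large $s$ this agrees with (\ref{pair}).

\subsection{The Regularized Pairing}
\begin{lem}
The pairing $[,]_s$ descends to $\Phi(X)\times\Phi'(X^h)$.
\end{lem}
Proof: By the symmetry $g\mapsto g^{-1}$, it suffices to treat the first variable. Invariance under $MK_1$ is clear. For $A\in\f p$ and $t\gg0$, integration by parts and (\ref{dpsi}) give
$$\int_{G_1}(F_{Ax,y}\,c_{u,v}+F_{x,y}\,c_{Au,v})\,\Psi^t\,dg=t\int_{G_1}\tr(Az)\,F_{x,y}\,c_{u,v}\,\Psi^t\,dg .$$
Since $\tr(Az)F_{x,y}\in\mc F\Psi^s$, the integral on the right has no pole at $t=0$. So the left side vanishes there. Q.E.D.

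\medskip
We obtain a linear map
$$\beta_X:\Phi(X)\longrightarrow\Phi'(X^h)^h .$$
It is natural in $X$ by Lemma \ref{coef}(1). The next argument is adapted from \cite[Section 2]{LM}.

\begin{lem}\label{inj}
$\beta_N$ is injective for $N=N(E,s)$.
\end{lem}
Proof: Let $\xi=\sum e_i\otimes u_i\in(E\otimes\sigma)^{K_1}$ lie in the kernel. Then the continuation of (\ref{ball}) vanishes at $s$ for every $v$ and every polynomial $f_y$. Multiplying $f_y$ by the polynomial $\det(1-z)^k$ amounts to replacing $s$ by $s+k$. For large $k$, $\varphi_{\xi,v}\det(1-z)^{s+k}d\mu$ is therefore a finite $E$-valued measure on the bounded set $\Omega$ which annihilates all polynomials. By the Weierstrass theorem it is zero. Hence
$$0=\varphi_{\xi,v}(0)=\sum_i\la u_i,v\ra e_i$$
for all $v$, and $\xi=0$. Q.E.D.

\subsection{Exactness}
\begin{thm}\label{exact}
For every $X\in\mc O_s$, the map $\beta_X$ is bijective and $\Phi_i(X)=\Phi_i'(X^h)=0$ for $i>0$. In particular $\Phi$ is exact on $\mc O_s$.
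\end{thm}
Proof: We treat $\sigma$ and $\sigma^h$ together. The assertion passes to extensions, by the long exact sequences and the five lemma. By Lemma \ref{stop}, it therefore suffices to prove it for $L=L(E,s)$, assuming it for the maximal proper submodule $Q$ of $N=N(E,s)$. Consider the commutative diagram
$$\begin{CD}
@. \Phi(Q) @>>> \Phi(N) @>>> \Phi(L) @>>> 0\\
@. @VV{\beta_Q}V @VV{\beta_N}V @VV{\beta_L}V @.\\
0 @>>> \Phi'(Q^h)^h @>>> \Phi'(N^h)^h @>>> \Phi'(L^h)^h @>>> 0 .
\end{CD}$$
The top row is exact. The bottom row is exact because $\Phi_1'(Q^h)=0$.

Since $\beta_Q$ is injective, so is $\Phi(Q)\to\Phi(N)$. With (\ref{verma}) this gives $\Phi_1(L)=0$. For $i\ge2$ we have $\Phi_i(L)\cong\Phi_{i-1}(Q)=0$. Since $\beta_Q$ is surjective and $\beta_N$ is injective by Lemma \ref{inj}, the snake lemma shows that $\beta_L$ is injective. As $L^h\cong L$, it follows that $\dim\Phi(L)\le\dim\Phi'(L)$.

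Exchanging $\sigma$ and $\sigma^h$ gives the opposite inequality, and also $\Phi_i'(L)=0$ for $i>0$. Hence $\beta_L$ is bijective. Q.E.D.

\subsection{Proof of Theorem \ref{second}}
Apply Theorem \ref{exact} with $s=0$ to each $L_\tau$. This gives the vanishing of the higher homology. By Lemma \ref{coef}(3), the pairing $(,)_\pi$ on (\ref{sum}) is the direct sum of the pairings $[,]_0$, tensored with the inner products of the $\tau$. So it is nondegenerate. It is $(\f g_2,MK_2)$-invariant because the integrand is.

For irreducibility we use a result of Geng and Wu \cite{GW}, which builds on \cite{Howe}. The degree of an $MK_2$-type is the least degree in which it occurs in $\mc P$. Their result is:
\begin{itemize}
\item[(E)] An $MK_2$-type of lowest degree in $\Theta(\pi)$ has the same multiplicity in $\Theta(\pi)$ and in $\theta(\pi)$.
\end{itemize}
Suppose $\Theta(\pi)\ne0$, and let $\tau$ be such a type. By nondegeneracy, $\tau$ is also of lowest degree in $\Theta(\pi^h)$. Let $S\subseteq\Theta(\pi)$ be the annihilator of the maximal proper submodule of $\Theta(\pi^h)$. Then $S\cong\theta(\pi^h)^h$ is irreducible and contains $\tau$. By (E), the maximal proper submodule of $\Theta(\pi)$ does not contain $\tau$, so it does not contain $S$. Hence $S=\Theta(\pi)$. Q.E.D.

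\section{Part IV: Signatures and Unitarity}
Until the end of the proof of the Main Theorem, $\pi$ is unitary and regular at every $s\ge0$. We identify $\sigma^h$ with $\sigma$.

By a {\it Hermitian module} we mean an object $X$ of $\mc O_s$, $s\ge0$, with a nondegenerate invariant Hermitian form. We always give $L(E,s)$ the Shapovalov form. By Lemma \ref{coef}(2) and Theorem \ref{exact}, $[,]_s$ is a nondegenerate Hermitian form on $\Phi(X)$. For a finite dimensional Hermitian space of signature $(a,b)$, put $\sg=a-b$. Define elements of $\mb Z^{\mc E}\times\mb Z$ by
\begin{align*}
\iota(X)&=\big((\sg\Hom_{MU}(E',X))_{E'\in\mc E},\ \sg\Phi(X)\big),\\
\Delta(X)&=\big((\dim\Hom_{MU}(E',X))_{E'\in\mc E},\ \dim\Phi(X)\big).
\end{align*}
The second is defined for every $X\in\mc O_s$. By (\ref{verma}), $\Delta(N(E,s))$ does not depend on $s$. Let $\Gamma$ be the subgroup generated by these elements as $E$ runs over $\mc E$.

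\begin{lem}\label{graph}
$\Delta(X)\in\Gamma$ for all $X\in\mc O_s$, $s\ge0$. An element of $\Gamma$ is determined by its component in $\mb Z^{\mc E}$.
\end{lem}
Proof: By Theorem \ref{exact}, $\Delta$ is additive on short exact sequences. The Verma modules generate the Grothendieck group, so the first assertion follows. For the second, take a nontrivial finite sum $\sum n_E\Delta(N(E,s))$. Choose $E$ with $n_E\ne0$ on which the eigenvalue of $J$ is least. The $E$-coordinate of the sum is $n_E\ne0$. Q.E.D.

\medskip
Our aim is to prove that $\iota(X)$ also lies in $\Gamma$.

\subsection{Composition Factors}
\begin{lem}\label{witt}
For a Hermitian module $X$, $\iota(X)$ is an integral linear combination of the $\iota(L)$, where $L$ runs over the composition factors of $X$.
\end{lem}
Proof: We use induction on the length. Let $S\subseteq X$ be a simple submodule. The form restricted to $S$ is a real multiple of the Shapovalov form. If the multiple is nonzero, then $X=S\oplus S^\perp$ and $\iota(X)=\pm\iota(S)+\iota(S^\perp)$.

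Otherwise $S\subseteq S^\perp$ and $X/S^\perp\cong S^h\cong S$. By exactness, $\Phi(S)\subseteq\Phi(S^\perp)\subseteq\Phi(X)$, and the codimension of $\Phi(S^\perp)$ is $\dim\Phi(S)$. By naturality, $\Phi(S)$ is orthogonal to $\Phi(S^\perp)$. So $\Phi(S^\perp)=\Phi(S)^\perp$, and
$$\sg\Phi(X)=\sg\big(\Phi(S)^\perp/\Phi(S)\big)=\sg\Phi(S^\perp/S).$$
The same argument applies to $\Hom_{MU}(E',\cdot)$. Thus $\iota(X)=\iota(S^\perp/S)$. Q.E.D.

\subsection{Crossing a Point of Reducibility}
We recall the Jantzen filtration of $N=N(E,s)$ (see \cite[Section 3]{Vogan}). Let $N^j$ be the set of values $x(0)$ of polynomial curves $x(t)$ in $S(\f h^+)\otimes E$ such that the functional $\la\,\cdot\,,x(t)\ra_{s+t}$ is divisible by $t^j$. We call such a curve a $j$-lift of $x(0)$. The $N^j$ are submodules, $N^1$ is the maximal proper submodule, and $N^j=0$ for large $j$. The quotient $N^j/N^{j+1}$ is a Hermitian module for the form
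$$\lim_{t\to0}t^{-j}\la x'(t),x(t)\ra_{s+t},$$
computed with any $j$-lifts. For $j=0$ it is $L(E,s)$.

\begin{lem}\label{wall}
Let $s\ge0$. For all sufficiently small real $t\ne0$ with $s+t\ge0$,
$$\iota(L(E,s+t))=\sum_j(t/|t|)^j\,\iota(N^j/N^{j+1}).$$
\end{lem}
Proof: By (D), $L(E,s+t)=N(E,s+t)$ for small $t\ne0$. For each $j$, choose elements $\xi_{j,a}\in N^j\otimes\sigma$ whose images form a basis of $\Phi(N^j/N^{j+1})$. By exactness and (\ref{verma}), their total number is $\dim\Phi(N(E,s+t))$. Deform $\xi_{j,a}$ to $\xi_{j,a}(t)$ by replacing its components in $N^j$ with $j$-lifts.

Let $x(t)$ be a $j$-lift. The Shapovalov form sends it to $t^jy(t)\in N(E,s+t)^h$, where $y(t)$ is a polynomial curve. For any polynomial curve $x'(t)$ and any $u,u'\in\sigma$,
\begin{equation}\label{order}
[x'(t)\otimes u',\ x(t)\otimes u]_{s+t}=t^j\,[x'(t)\otimes u',\ y(t)\otimes u]_{s+t}.
\end{equation}
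The bracket on the right is a finite sum $\sum_nt^nZ(s+t;F_n,c_{u',u})$ with $F_n\in\mc F$. So it is continuous at $t=0$. The restriction of $y(0)$ to $N^j$ is the functional that $x(0)$ defines through the form on $N^j/N^{j+1}$. If $x'(0)\in N^j$, naturality therefore shows that the value of this bracket at $t=0$ is the product of $x'(0)\otimes u'$ and $x(0)\otimes u$ in $\Phi(N^j/N^{j+1})$.

Consider the Gram matrix of the vectors $|t|^{-j/2}\xi_{j,a}(t)$ in $\Phi(N(E,s+t))$, and let $t$ tend to $0$ with fixed sign. By (\ref{order}) and Hermitian symmetry, its $(i,j)$ block is $O(|t|^{|i-j|/2})$. Its $(j,j)$ block tends to $(t/|t|)^j$ times the Gram matrix of $\Phi(N^j/N^{j+1})$. The limit is thus block diagonal, and it is nondegenerate by Theorem \ref{exact}. So for small $t$ the vectors form a basis, and the signature is that of the limit.

This proves the equality in the last coordinate. The same argument applies to each $\Hom_{MU}(E',\cdot)$. One interval of $t$ serves for all $E'$, since these signatures are constant on any interval where $N(E,s+t)$ is irreducible. Q.E.D.

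\begin{thm}\label{sign}
$\iota(X)\in\Gamma$ for every Hermitian module $X$. If the form on $X$ is positive definite, then so is the form on $\Phi(X)$.
\end{thm}
Proof: By Lemma \ref{witt}, it suffices to prove the first assertion for simple modules. Call $(E,s)$ {\it exceptional} if $s\ge0$ and $\iota(L(E,s))\notin\Gamma$. We claim that if $(E,s)$ is exceptional, then there is an exceptional $(E',s')$ with $s'\ge s$ and $E'\succ_{s'}E$.

Suppose not. By Lemma \ref{witt}, at every point $s'\ge s$ the terms with $j\ge1$ in Lemma \ref{wall} lie in $\Gamma$. Hence the class of $\iota(L(E,s'))$ modulo $\Gamma$ is locally constant on $[s,\infty)$, and so it is constant. For $s'\gg0$, (D) and Lemma \ref{large} give
$$\iota(L(E,s'))=\Delta(N(E,s'))\in\Gamma.$$
This contradicts the choice of $(E,s)$ and proves the claim. Repeated use of the claim produces a sequence forbidden by Lemma \ref{stop}. So no pair is exceptional.

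If $X$ is positive definite, $\iota(X)$ and $\Delta(X)$ are elements of $\Gamma$ with the same component in $\mb Z^{\mc E}$. By Lemma \ref{graph}, $\sg\Phi(X)=\dim\Phi(X)$. Q.E.D.

\subsection{Proof of the Main Theorem}
By Theorem \ref{mero}, a convergent $\pi$ is regular at every $s\ge0$, and the two definitions of $(,)_\pi$ agree for it. So we may assume regularity. Each $L_\tau$ is a positive definite Hermitian module in $\mc O_0$. By Theorem \ref{sign} and (\ref{sum}), $(,)_\pi$ descends to a positive definite invariant form on $\Theta(\pi)$. This proves (1) and (2). A unitary module of finite length is semisimple. If $\Theta(\pi)\neq0$, it has a unique maximal proper submodule, so it is irreducible. Q.E.D.

\begin{cor}[Li's conjecture]\label{smooth}
Let $\pi$ be unitary, and suppose (\ref{li}) converges absolutely for all smooth vectors. Then the form is positive semidefinite on smooth vectors. If it is nonzero, the associated Hilbert space is an irreducible unitary representation of $MG_2$ with Harish-Chandra module $\theta(\pi)$.
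\end{cor}
Proof: By the closed graph theorem, the map sending $(\phi,\psi,u,v)$ to the integrand in $L^1(G_1)$ is separately continuous. The spaces of smooth vectors are Fr\'echet spaces, so the map is jointly continuous. Positivity now follows from Theorem \ref{main} by density, and $\Theta(\pi)$ is dense in the Hilbert space. The $MK_2$-isotypic components of $\Theta(\pi)$ are finite dimensional, so $\Theta(\pi)$ is the whole space of $MK_2$-finite vectors. Q.E.D.

\subsection{$G_1=Sp_{2n}(\mb R)$}
For $a,b\in\mb R^r$, write $a\prec b$ if $a_1+\cdots+a_k<b_1+\cdots+b_k$ for every $k$. Put $\mathbf 1=(1,\ldots,1)$. Let $\rho$ be the half sum of the positive restricted roots of $G_1$, and let $a(t)$ be the element of the split torus with standard coordinates $e^{t_1},\ldots,e^{t_r}$. As in \cite{He}, leading exponents are not shifted by $\rho$.

\begin{cor}
Let $(G_1,G_2)=(Sp_{2n}(\mb R),O(p,q))$, with $p,q$ arbitrary. Let $\pi$ be unitary, and suppose that every leading exponent $v$ of $\pi$ satisfies
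$$\Re(v)-\frac{p+q}2\,\mathbf 1\prec-2\rho .$$
Then the conclusions of Theorem \ref{main} hold.
\end{cor}
Proof: Let $v_0$ be the vector whose partial sums are the maxima of the partial sums of the $\Re(v)$. It satisfies the same strict inequality. On $t_1\ge\cdots\ge t_n\ge0$, the matrix coefficients of $\pi$ are bounded by $e^{v_0\cdot t}$ times a polynomial \cite[Theorem 8.47]{Knapp}. Those of $\mc P$ are bounded by multiples of $\prod(\cosh t_i)^{-(p+q)/2}$. The Haar density is $O(e^{2\rho\cdot t})$. So $\pi$ is convergent. Q.E.D.

\medskip
The corresponding corollary of \cite{He} requires $n<p\le q$ and the nonvanishing of $(,)_\pi$. Its bound on the $k$-th partial sum of $\Re(v)$ is smaller by $k(k+1)/2$.

\subsection{$G_1=O(p,q)$}
For $G_2=Sp_{2n}(\mb R)$, the Gaussian coefficient has absolute value $\prod(\cosh t_i)^{-n}$. The same estimate gives the following.

\begin{cor}
Let $\pi$ be unitary. Suppose its matrix coefficients are $O(e^{v\cdot t})$ on $t_1\ge\cdots\ge t_r\ge0$, where $r=\min(p,q)$ and $v-n\mathbf 1\prec-2\rho$. Then the conclusions of Theorem \ref{main} hold.
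\end{cor}

We now test the Main Theorem on $G_1=O(p,1)$. Put $\rho=(p-1)/2$ and $\nu_0=n-\rho$, and assume $1\le\nu_0<\rho$. Then $G_1$ is the smaller group. An example is $(O(5,1),Sp_6(\mb R))$. The character of $MK_1$ on $\phi_0$ is trivial on the identity component, so it extends to a character $\chi$ of $MG_1$. For $0<\nu<\rho$, let $\pi_\nu$ be the spherical complementary series with parameter $\nu$, tensored with $\chi$. Let $\eta$ be the character of $G_1$ that is trivial on $O(p)$ and nontrivial on $O(1)$.

\begin{thm}\label{example}
The lifts $\theta(\pi_\nu)$ and $\theta(\pi_\nu\otimes\eta)$ are nonzero. Moreover:
\begin{enumerate}
\item If $\nu<\nu_0$, then $\pi_\nu$ is convergent and $\theta(\pi_\nu)$ is unitary.
\item If $\nu>\nu_0$, the largest real pole for $\pi_\nu$ is $(\nu-\nu_0)/2$, and $\theta(\pi_\nu)$ is not unitary.
\item If $\nu_0\le\nu<\nu_0+1$, then $\pi_\nu\otimes\eta$ is not convergent, but it is regular at every $s\ge0$. Hence its lift is unitary.
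\end{enumerate}
\end{thm}
Proof: Write $\mc P=\mb C[x_{aj},y_j]$, with $1\le a\le p$ and $1\le j\le n$. Put
$$Y_a=\sum_j\Big(x_{aj}y_j+\frac{\partial^2}{\partial x_{aj}\partial y_j}\Big),\qquad X_{jk}=\sum_ax_{aj}x_{ak}+\frac{\partial^2}{\partial y_j\partial y_k}.$$
The $iY_a$ give the action of the standard basis of $\f p$. The $X_{jk}$ and their adjoints come from the complexification of $\f g_2$.

The space $\f h^+$ acts by the polynomials $r_a=\sum_jx_{aj}y_j$, which are algebraically independent. So for $\tau=\mb C\phi_0$, and for $\tau$ the span of the $y_j$, the module $L_\tau$ is a full Verma module $N(E,0)$ with $\dim E=1$. The restriction of $E$ to $MK_1$ is $\chi$ in the first case and $\chi\eta$ in the second. By (\ref{verma}), both lifts are nonzero.

The spherical function is positive and is asymptotic to a positive multiple of $e^{(\nu-\rho)t}$. The Haar density is $(\sinh t)^{2\rho}$, and $\Psi(a(t))=(\cosh t)^{-2}$. With Lemma \ref{bound}, this shows that for real $s$ the integrals (\ref{zeta}) all converge absolutely if and only if $2s>\nu-\nu_0$. For $\pi_\nu$, the integral formed with the Gaussian and the spherical function tends to $+\infty$ as $2s$ decreases to $\nu-\nu_0$. This proves (1) and the first assertions of (2) and (3).

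A direct computation gives
$$\sum_aY_a^2\,\phi_0=\sum_ar_a^2+pn,\qquad\sum_{j,k}X_{jk}X_{jk}^*\,\phi_0=\sum_ar_a^2+n(n+1).$$
On the spherical vector of $\pi_\nu$, the operator $\sum Y_a^2$ acts by $\rho^2-\nu^2$. The type $\mb C\phi_0$ has degree $0$, so by (E) the image of $\phi_0$ in $\pi_\nu\otimes\theta(\pi_\nu)$ is nonzero. On this image $\sum X_{jk}X_{jk}^*$ acts by
$$\rho^2-\nu^2-pn+n(n+1)=\nu_0^2-\nu^2 .$$
This operator is nonnegative in every unitary representation of $MG_2$. This proves (2).

For (3), write $m(a(t))=(\cosh t)^{-h}$ with $h\in\f u$. On every $E\in\mc E$ the eigenvalues of $h$ lie in $\{n,n+1,\ldots\}$. Let $\gamma\in MK_1$ be the element that acts as $(-1)^h$. It covers the matrix which is $-1$ on the plane where $a(t)$ acts and $1$ on its orthogonal complement. So $\gamma$ commutes with $a(t)$, $\chi(\gamma)=(-1)^n$ and $\eta(\gamma)=-1$. By the definition of $\mc F$, each $F\in\mc F$ satisfies
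$$F(k_1a(t)k_2)=e^{-nt}\big(F^0(k_1,k_2)+O(e^{-t})\big),\qquad F^0(k_1\gamma,k_2)=(-1)^nF^0(k_1,k_2).$$
Let $c$ be a matrix coefficient of $(\pi_\nu\otimes\eta)^c$. Since $\nu\ge1$, the asymptotic expansion for the spherical principal series \cite[Chapters VII and VIII]{Knapp} gives
$$c(k_1a(t)k_2)=e^{(\nu-\rho)t}\big(c^0(k_1,k_2)+O(e^{-t})\big),\qquad c^0(k_1\gamma,k_2)=(-1)^{n+1}c^0(k_1,k_2).$$
Hence $F^0c^0$ has integral zero over $K_1\times K_1$, and the average of $Fc$ is $O(e^{(\nu-\rho-n-1)t})$. So $Z(s;F,c)$ is holomorphic for $2\Re s>\nu-\nu_0-1$. This region contains $[0,\infty)$. Q.E.D.

\medskip
One case lies between the Main Theorem and Theorem \ref{example}(2). If there is a pole at $0$, then $\Phi$ need not be exact and $\Theta(\pi)$ may be reducible, as in the exceptional case of \cite{LM}. Our argument does not apply, and we leave the following open.

\begin{conj}\label{endpoint}
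If $\pi$ is unitary and regular at every real $s>0$, then $\theta(\pi)$ is zero or unitary.
\end{conj}

\end{document}
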